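\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
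\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Newton--Okounkov bodies for moduli of sheaves]{Newton--Okounkov bodies for moduli spaces of sheaves on the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the sections of every line bundle on the moduli spaces of semistable sheaves of rank $r\ge2$ on $\P^2$, for all Chern classes above the Dr\'ezet--Le Potier curve. The sections are polynomials in $r$ colored sets of points of the plane, and we find all of their trailing terms. This gives a positive formula for the Verlinde numbers of $\P^2$ in every rank, and shows that the Newton--Okounkov bodies are explicit rational polytopes. The same results hold on Hirzebruch surfaces when $c_2$ is large.
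\end{abstract}

\maketitle

\section{Introduction}

This paper computes the spaces of sections of line bundles on moduli spaces of higher rank sheaves on the complex projective plane.

In rank one, moduli spaces of sheaves on a surface are Hilbert schemes of points. Haiman \cite{H} described the sections of $\CO(m)$ on $\Hilb^n(\C^2)$ as symmetric or alternating polynomials vanishing to order $m$ on the diagonals. Cavey \cite{C1} found their trailing terms and bounded the Newton--Okounkov bodies for projective toric surfaces. He also counted the sections of ample bundles for Hirzebruch surfaces \cite{C2}. Cavey, Gorsky, Oblomkov and Turner \cite{CGOT,CGOT2} treated the blowup of $\C^2$ and, through an isomorphism in codimension one, the nested Hilbert scheme.

Much less is known in higher rank. The effective cones for $\P^2$ were found by Coskun, Huizenga and Woolf \cite{CHW}. The dimensions of the spaces of sections are the analogues for surfaces of the Verlinde numbers. They have been computed in special cases motivated by strange duality, for instance in \cite{Da,Y}, and by a wall-crossing algorithm for Donaldson line bundles in rank two \cite{GNY,G}. For rank two bundles on a curve, the Verlinde numbers count lattice points of a polytope \cite{JW}. We prove a result of this kind for $\P^2$, in every rank and for every line bundle, nef or not.

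Let $\bv\in K(\P^2)$ have rank $r\ge 2$, and let $M(\bv)$ be the moduli space of Gieseker semistable sheaves of class $\bv$. After a twist we may write
\[
\bv=c[\CO(-1)]+(r-c)[\CO]-n[\pt],\qquad 0\le c<r,
\]
so that $c_1=-c$ and $c_2=n+\binom c2$. Let $\mu$ be the slope, $\disc=\mu^2/2-\mathrm{ch}_2/r$ the discriminant, and $\delta$ the Dr\'ezet--Le Potier function \cite{DLP}. We assume throughout that
\begin{equation}\label{eq: DLP}
\disc(\bv)>\delta(\mu(\bv)),
\end{equation}
which is automatic if $\disc(\bv)>1$. The other nonempty moduli spaces are points or moduli spaces of Kronecker modules \cite{D1}. Under \eqref{eq: DLP}, the variety $M(\bv)$ is normal, its non-stable locus has codimension at least two, and
\[
\bw\mapsto\lambda(\bw)=\det R\Gamma(V\otimes \bw)^{-1}
\]
is an isomorphism from $\bv^\perp=\{\bw:\chi(\bv\otimes\bw)=0\}\simeq\Z^2$ to $\Pic M(\bv)$ \cite{D2}.

Let $\bw\in \bv^\perp$ have rank $\rho$ and first Chern class $d$. A \emph{color} is an element $s\in\{0,\dots,r-1\}$, read modulo $r$. Put
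\begin{equation}\label{eq: plane data}
(m_s,\chi_s)=\begin{cases}(d,\ \chi(\bw(-1)))& s\le c,\\ (d+\rho,\ \chi(\bw))& s>c,\end{cases}
\qquad
e_s=\begin{cases}-1&s=0,\\0&s\ne0,\end{cases}
\end{equation}
and
\begin{equation}\label{eq: h kappa}
h_s=(n-1)m_s-\chi_s,\qquad \kappa_s=\begin{cases}-\rho&s=c,\\0&s\ne c.\end{cases}
\end{equation}
Let $I$ be the set of pairs $p=(s,i)$, where $s$ is a color and $1\le i\le n$, in lexicographic order. We use variables $x_p,y_p$ for $p\in I$. For $b\in\R^I$ we write $|b|_s=\sum_ib_{s,i}$, and for a real number $t$ we write $t_+=\max\{t,0\}$.

\begin{definition}
Let $R(\bw)$ be the space of polynomials $g=\sum_b g_b(x)y^b$ such that, for each color $s$:
\begin{enumerate}[label=(R\arabic*)]
\item if $p\neq q$ have color $s$, then $g\in(x_p-x_q,y_p-y_q)^{m_s}$, and exchanging $(x_p,y_p)$ with $(x_q,y_q)$ multiplies $g$ by $(-1)^{m_s}$;
\item if $p$ has color $s$ and $q$ has color $s+1$, then $(x_p-x_q)^{(\kappa_s+b_q-b_p)_+}$ divides $g_b$ for all $b$;
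\item if $p$ has color $s$, then each term $x^ay^b$ of $g$ has $0\le b_p\le m_s$ and $0\le a_p\le h_s+e_sb_p$;
\item if $s\ne c$, then each term of $g$ has $|b|_s-|b|_{s+1}=\chi_s$.
\end{enumerate}
\end{definition}

Our first result describes the Cox ring of $M(\bv)$.

\begin{theorem}\label{thm: sections}
For all $\bw\in\bv^\perp$ there are isomorphisms $H^0(M(\bv),\lambda(\bw))\simeq R(\bw)$, compatible with multiplication.
\end{theorem}

The \emph{trailing term} of $g\neq0$ is the term $x^ay^b$ for which $(b,a)$ is lexicographically smallest, and we write $\nu(g)=(b,a)$. For $p\ne q$ define
\[
N_{pq}(b)=N_{qp}(b)=\begin{cases}
m_s-|b_p-b_q|&\text{if $p$ and $q$ have color $s$},\\
(\kappa_s+b_q-b_p)_+&\text{if $p$ has color $s$ and $q$ has color $s+1$},\\
0&\text{if the colors are neither equal nor adjacent.}
\end{cases}
\]
When $r=2$ the second line applies in two ways, and we take the larger value.

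\begin{theorem}\label{thm: trailing}
A pair $(b,a)\in\Z^I\times\Z^I$ is the trailing exponent of a section of $\lambda(\bw)$ if and only if:
\begin{enumerate}
\item $0\le b_{s,1}\le\dots\le b_{s,n}\le m_s$ for all $s$;
\item $|b|_s-|b|_{s+1}=\chi_s$ for all $s\ne c$;
\item for all $s$ and all $p$ of color $s$,
\[
\sum_{q<p}N_{pq}(b)\ \le\ a_p\ \le\ h_s+e_sb_p-\sum_{q>p}N_{pq}(b);
\]
\item if $b_{s,i}=b_{s,i+1}$, then $a_{s,i+1}\ge a_{s,i}+m_s$.
\end{enumerate}
\end{theorem}

These pairs are easy to count. For $p$ of color $s$, define the \emph{vacancy number}
\[
P_p(b)=h_s+e_sb_p-\sum_{q\ne p}N_{pq}(b).
\]
A \emph{block} of $b$ is a maximal set $B$ of indices of one color on which $b$ is constant. The vacancy number has a constant value $P_B(b)$ on each block.

\begin{corollary}\label{cor: count}
For every $\bw\in\bv^\perp$,
\[
\dim H^0(M(\bv),\lambda(\bw))=\sum_b\ \prod_{\text{blocks }B}\binom{P_B(b)+|B|}{|B|},
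\]
where $b$ runs over the integer solutions of (1) and (2) whose vacancy numbers are all nonnegative.
\end{corollary}

Thus the sections are counted by rigged configurations in the sense of \cite{KR}, attached to a cyclic quiver with $r$ vertices. Passing to multiples of $\bw$ gives the Newton--Okounkov bodies.

\begin{theorem}\label{thm: NO}
The Newton--Okounkov body of $\lambda(\bw)$ with respect to $\nu$ is the closure $\Delta(\bw)$ of the set of real solutions of (1)--(4). It is a rational polytope. If $\lambda(\bw)$ is big, then $\dim\Delta(\bw)=\dim M(\bv)$ and
\[
\vol\lambda(\bw)=(\dim M(\bv))!\cdot\vol\Delta(\bw),
\]
where the volume on the right is the lattice volume in the affine span.
\end{theorem}

For $\rho=0$ and $d>0$, the bundle $\lambda(\bw)$ is a Donaldson line bundle, which is nef and big \cite[\S8.2]{HL}. Its top self-intersection is therefore the normalized volume of an explicit polytope. For $r=2$ these numbers are Donaldson invariants of $\P^2$.

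The proofs pass through a Hirzebruch surface $\pi:X=\F_e\to\P^1$, $e\geq0$. Let $f$ be a fiber, and let $D_0$ and $D_\infty\sim D_0+ef$ be disjoint sections. For each color put
\[
A_s=\begin{cases}\CO(-D_\infty)&s<c,\\ \CO&s\ge c,\end{cases}\qquad
B_s=\begin{cases}\CO(-D_\infty)&s\le c,\\ \CO&s> c.\end{cases}
\]
After a twist, every class of rank $r$ on $X$ has the form
\begin{equation}\label{eq: v on X}
\bv=\sum_{s}[A_s(-\epsilon_sf)]-n[\pt],\qquad 0\le c<r,\quad\epsilon_s\in\{0,1\}.
\end{equation}
For $\bw\in\bv^\perp\subset K(X)$ of rank $\rho$, we keep \eqref{eq: h kappa} and replace \eqref{eq: plane data} by
\begin{equation}\label{eq: X data}
m_s=\chi(\bw\otimes B_s|_f),\quad \chi_s=\chi(\bw\otimes B_s(-\epsilon_sf)),\quad
e_s=\begin{cases}\epsilon_{r-1}-\epsilon_0-e&s=0,\\ \epsilon_{s-1}-\epsilon_s&s\ne0.\end{cases}
\end{equation}

\begin{theorem}\label{thm: Hirzebruch}
Fix a polarization of $X$, a rank $r\ge2$ and a first Chern class. For all sufficiently large $n$ and all $\bw\in\bv^\perp$, the space of sections of $\lambda(\bw)$ on the moduli space of stable sheaves of class $\bv$ is $R(\bw)$. Its trailing terms, its dimension and the Newton--Okounkov body are given by the formulas above.
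\end{theorem}

The proof has two independent parts. In Sections \ref{sec: model} and \ref{sec: sections} we equip a sheaf with flags along $D_0$ and $D_\infty$. Up to codimension two and a torus action, the resulting space is a blowup of a product of $r$ Quot schemes of $\P^1$. Each Quot scheme has the same sections as a Hilbert scheme of points, and this leads to $R(\bw)$. In Section \ref{sec: trailing} we find the trailing terms. Necessity follows Cavey's argument in \cite{C1}. For sufficiency, we construct polynomials that satisfy one of the two bounds on $a_p$ in (R3), and merge them by a Frobenius splitting.

Several ingredients have precedents. The colored points are versions of the coordinates on affine zastava spaces \cite{FR,BFN}, and the sums in Lemma \ref{lem: one chart} are modeled on the monopole operators of \cite{BFN}. Hilbert schemes were Frobenius split in \cite{KT}. Lemma \ref{lem: merge} is an elementary instance of valuative independence, which is studied by other methods in \cite{BL}.

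\section{A birational model}\label{sec: model}

In this section $X=\F_e$, and $\bv$ is given by \eqref{eq: v on X} with $n\ge1$. An open subset or substack is \emph{large} if its complement has codimension at least two. A vector bundle on $\P^1$ is \emph{balanced} if the degrees of its summands differ by at most one. The symbol $\vee$ denotes the derived dual.

\subsection{Parabolic sheaves and chains}

Let $\gamma:\CX\to X$ be the stack of $r$-th roots of $D_0$ and $D_\infty$. It has line bundles $\CO(i,j)$ and tautological sections $z_0$ of $\CO(1,0)$ and $z_\infty$ of $\CO(0,1)$. The functor $\gamma_*$ is exact, and
\begin{equation}\label{eq: root}
\begin{gathered}
\gamma_*\CO(i,j)=\CO(\lfloor i/r\rfloor D_0+\lfloor j/r\rfloor D_\infty),\\
\CO(-r,r)=\CO(ef),\qquad K_\CX=\CO(-1,-1)\otimes\CO(-2f).
\end{gathered}
\end{equation}
We also write $\pi$ for the map $\CX\to\P^1$, and omit $\pi^*$ from the notation.

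A torsion-free sheaf $\CV$ on $\CX$ is equivalent to the torsion-free sheaf $V=\gamma_*\CV$ together with $r$-step filtrations of $V|_{D_0}$ and $V|_{D_\infty}$ \cite{BV}. The filtrations are the images of $\gamma_*\CV(-j,0)$ and $\gamma_*\CV(0,-j)$, and flat families correspond to filtrations with flat graded pieces.

For $s\in\Z$ put
\[
\CA_s=\CO(r-1-s,\ s-c),\qquad \CB_s=\CO(r-1-s,\ s-c-1).
\]
We have maps $z_0:\CB_s\to\CA_{s-1}$ and $z_\infty:\CB_s\to\CA_s$. For $0\le s<r$ we have $\gamma_*\CA_s=A_s$ and $\gamma_*\CB_s=B_s$. The graded pieces of $\CV_0=\bigoplus_{s=0}^{r-1}\CA_s(-\epsilon_sf)$ are line bundles. Starting from the smallest subsheaf, their degrees on $D_0$ and on $D_\infty$ are
\begin{equation}\label{eq: degrees}
(-\epsilon_0,\dots,-\epsilon_{r-1})\quad\text{and}\quad
(-\epsilon_{c-1}-e,\dots,-\epsilon_0-e,\ -\epsilon_{r-1},\dots,-\epsilon_c).
\end{equation}
A torsion-free sheaf $\CV$ has \emph{type $\bv$} if $V$ has class $\bv$ and the graded pieces have rank one and degrees \eqref{eq: degrees}. It is \emph{regular} if its restriction to a general fiber of $\pi$ is isomorphic to that of $\CV_0$.

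\begin{definition}
A \emph{chain} $C$ is a diagram of coherent sheaves on $\P^1$
\[
\cdots\longleftarrow L_{s-1}\xrightarrow{\ u_s\ }T_s\xleftarrow{\ v_s\ }L_s\xrightarrow{u_{s+1}}T_{s+1}\longleftarrow\cdots
\]
on which the shift $s\mapsto s+r$ is the twist by $\CO(e)$. We require that $T_s$ is torsion of length $n$, and that $L_s$ has rank one and degree $l_s$, where $l_s=n+\epsilon_s$ for $0\le s<r$. We let $\CV_C$ be the derived dual of the complex
\begin{equation}\label{eq: complex}
\bigoplus_{s=0}^{r-1}L_s\otimes\CA_s^{-1}\xrightarrow{\ z_0u+z_\infty v\ }\bigoplus_{s=0}^{r-1}T_s\otimes\CB_s^{-1}
\end{equation}
placed in degrees $0$ and $1$. The chain is \emph{admissible} if $\CV_C$ is a torsion-free sheaf.
\end{definition}

The sheaves $L_s$ may have torsion. At a point $\xi\in\CX$ over $x\in\P^1$, the differential in \eqref{eq: complex} induces maps
\[
\theta_\xi:\bigoplus_s\Tor_1(L_s,\C_x)\to\bigoplus_s\Tor_1(T_s,\C_x),\qquad
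\eta_\xi:\bigoplus_sL_s\otimes\C_x\to\bigoplus_sT_s\otimes\C_x.
\]

\begin{lemma}\label{lem: admissible}
A chain is admissible if and only if $\theta_\xi$ is injective for all $\xi$ and $\eta_\xi$ is surjective for all but finitely many $\xi$. In that case $\CV_C$ is regular of type $\bv$. Its graded pieces on $D_0$ are the duals of the complexes $[L_s\to T_s]$ for $0\le s<r$, and those on $D_\infty$ are the duals of $[L_s\to T_{s+1}]$ for $c\le s<c+r$.
\end{lemma}

\begin{proof}
The derived fiber of $\CV_C$ at $\xi$ lies in degrees $-1,0,1$. It has $H^1=(\ker\theta_\xi)^*$ and $H^{-1}=(\operatorname{coker}\eta_\xi)^*$. So the conditions say that $\CV_C$ is locally a complex of vector bundles in degrees $-1,0$ whose differential is injective on fibers away from finitely many points. On a smooth surface this characterizes torsion-free sheaves.

Regularity is clear from \eqref{eq: complex}, and the graded pieces are found by setting $z_0=0$ or $z_\infty=0$. The sheaves $(\CA_s/\CB_s)|_f$ are the $r$ simple sheaves at one stacky point, and their classes add up to $[\pt]$. Hence $[\CV_C]=[\CV_0]-n[\pt]$, and the type is $\bv$.
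\end{proof}

The converse is a relative form of the tilting equivalence for a weighted projective line \cite{GL}.

\begin{lemma}\label{lem: chains}
Every regular sheaf $\CV$ of type $\bv$ is isomorphic to some $\CV_C$. Isomorphisms between admissible chains correspond bijectively to isomorphisms between their sheaves, and are determined by their effect on the $L_s$ modulo torsion.
\end{lemma}

\begin{proof}
Let $-2\le i+j\le1$. By \eqref{eq: root}, $R\pi_*\CO(i,j)$ vanishes unless $(i,j)$ is congruent modulo $(-r,r)$ to $(0,0)$, $(1,0)$, $(0,1)$ or $(-1,-1)$. For these four pairs it equals $\CO$, $\CO$, $\CO$ and $\CO[-1]$.

Put $K_s=R\pi_*(\CV\otimes\CA_s^{-1})$, and let $\CV'$ be the cone of the evaluation map $\bigoplus K_s\otimes\CA_s\to\CV$. Let $\CV''$ be the cone of the analogous map for $\CV'$ and the $\CB_s$. By the vanishing above, $R\pi_*(\CV''(i,j))=0$ for two consecutive values of $i+j$. The Koszul sequence of $z_0,z_\infty$ extends this to all $(i,j)$, so $\CV''=0$. We obtain a triangle
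\[
\bigoplus_s K'_s\otimes\CB_s\to\bigoplus_s K_s\otimes\CA_s\to\CV.
\]
The same vanishing shows that $K'_s=R\pi_*(\CV\otimes\CB_s^{-1}(-1,-1))$, and that the first arrow amounts to maps $K'_s\to K_{s-1}\oplus K_s$. These data are functorial in $\CV$.

Since $\CV$ is torsion-free and regular, $H^0(K_s)$ is a line bundle, $H^0(K'_s)=0$, and both sheaves $H^1$ are torsion. Therefore $L_s=K_s^\vee$ and $T_s=(K_s')^\vee$ are sheaves, of ranks one and zero. They have the required degrees because $\chi(\CV(i,j))=\chi(\CV_0(i,j))-n$. They form a chain $C$ with $\CV_C\simeq\CV$. This construction recovers a chain, and a map of chains, from its image under $C\mapsto\CV_C$. Finally, a map of torsion-free sheaves is determined on the generic fiber of $\pi$, where it is given by the maps of the $L_s$.
\end{proof}

\subsection{A blowup of a product of Quot schemes}

The variety
\[
Y_0=\prod_{s=0}^{r-1}\Quot^n\big(\CO(l_{s-1})\oplus\CO(l_s)\big)
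\]
is smooth, irreducible and projective of dimension $2rn$. It carries a family of chains with $L_s=\CO(l_s)$. This family is equivariant for the torus $G=(\C^\times)^r$ that scales the $L_s$.

Let $S_s$ be the ruled surface of one-dimensional quotients of $L_{s-1}\oplus L_s$. A general quotient $T_s$ consists of $n$ points $(x_p,[u_p:v_p])\in S_s$, which we index by the $p\in I$ of color $s$. Let $W_s\subset Y_0$ be the locus where
\begin{equation}\label{eq: center}
x_p=x_q,\qquad u_p=0,\qquad v_q=0
\end{equation}
for one $p$ of color $s$ and one $q$ of color $s+1$, while no other $x$-coordinates coincide and no other $u$ or $v$ vanishes. The $W_s$ are smooth and irreducible of codimension three, and none meets the closure of another. Remove the sets $\overline{W_s}\setminus W_s$ from $Y_0$, and blow up all the $W_s$. Call the result $Y_1$, and its exceptional divisors $Z_s$.

Over $Z_s$, the chain has a quotient $\C_{x_p}\xleftarrow{\sim}\C_{x_p}\xrightarrow{\sim}\C_{x_p}$ in the positions $T_s,L_s,T_{s+1}$, with zeros in the other positions modulo $r$. We replace the family on $Y_1$ by the kernel of its map to these quotients. This elementary modification is again a flat $G$-equivariant family of chains.

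\begin{lemma}\label{lem: Y}
There is a large $G$-invariant open subset $Y\subset Y_1$ such that:
\begin{enumerate}[label=(\alph*)]
\item at each point of $Y$, the cokernels of the $2r$ maps $u_s,v_s$ have total length at most one;
\item the chains parametrized by $Y$ are admissible;
\item the isomorphisms between the chains at two points of $Y$ are exactly the elements of $G$ taking one point to the other.
\end{enumerate}
\end{lemma}

\begin{proof}
The $2r$ maps fail to be surjective along distinct irreducible divisors of $Y_0$, generically with cokernel of length one. So (a) holds on a large open subset of $Y_0$. There either all $u_s$ or all $v_s$ are surjective. Hence $\eta_\xi$ is surjective at some point of each fiber, and (b) follows from Lemma \ref{lem: admissible}. Property (c) holds on $Y_0$ by the definition of a Quot scheme.

It remains to consider a general point of $Z_s$. Normalize $v_p=u_q=1$ in \eqref{eq: center}. Then $t=x_p-x_q$ is an equation of $Z_s$, and $u_p/t$, $v_q/t$ are nonzero coordinates on the fibers of $Z_s\to W_s$. Near $x=x_p$ the modified sheaves are
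\[
tT_s,\qquad (x-x_p,\ t)L_s,\qquad tT_{s+1}.
\]
Restrict them to $t=0$. The torsion of the middle sheaf is spanned by the class of $t$, which maps to the generator $t$ on both sides. The class of $x-x_p$ maps to $0$ on the left and to $-t$ on the right. The generators of $L_{s-1}$ and $L_{s+1}$ map to $(u_p/t)\,t$ and $(v_q/t)\,t$.

Thus all $2r$ maps are surjective, and $\theta_\xi=(z_\infty,z_0)$ is injective. This gives (a) and (b). Once the sheaves $L_j$ modulo torsion are trivialized, the class of $x-x_p$ is singled out among its lifts by mapping to zero on the left. Its image on the right determines the generators $t$, and hence the numbers $u_p/t$ and $v_q/t$. So the chain and the trivializations determine the point of $Z_s$. Together with Lemma \ref{lem: chains}, this gives (c).
\end{proof}

\subsection{Comparison with moduli of sheaves}

By Lemma \ref{lem: Y}, $Y$ carries a $G$-equivariant flat family $V=\gamma_*\CV_C$ of torsion-free sheaves of class $\bv$ on $X$.

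\begin{proposition}\label{prop: comparison}
Let $\CU$ be a nonempty open substack of the stack of simple torsion-free sheaves of class $\bv$ on $X$. Then its preimage $Y_\CU\subset Y$ is nonempty, and for each line bundle $\CL$ on $\CU$ pullback gives
\[
H^0(\CU,\CL)\simeq H^0(Y_\CU,\CL)^G.
\]
\end{proposition}

\begin{proof}
Let $\widetilde\CU$ be the stack of torsion-free sheaves $\CV$ of type $\bv$ with $\gamma_*\CV\in\CU$.

\emph{Step 1: $\widetilde\CU$ is smooth and its regular locus is large.} Each $\CV\in\widetilde\CU$ is simple, so Serre duality gives
\[
\Ext^2(\CV,\CV(-2f))^*=\Hom(\CV,\CV(-1,-1))=0.
\]
Likewise $\Ext^2(\CV,\CV)=0$, so $\widetilde\CU$ is smooth. Choose two fibers along which $\CV$ is locally free. By the displayed vanishing, restriction to these fibers is surjective on first order deformations. It is therefore a smooth morphism near $\CV$.

Its target is the square of the stack of bundles of rank $r$ and degree $-c$ on $\P^1$ with complete flags at two points. That stack is irreducible, and the rigid bundle $\CV_0|_f$ is an open point of it. A nonregular sheaf avoids this point on both fibers, which is a condition of codimension at least two. By Lemmas \ref{lem: admissible} and \ref{lem: chains}, a regular $\CV$ has class $[\CV_0]-n[\pt]$. So $\widetilde\CU$ has pure dimension $-\chi(\CV,\CV)=2rn-r$.

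\emph{Step 2: $[Y_\CU/G]$ is a large open substack of $\widetilde\CU$.} By Lemmas \ref{lem: chains} and \ref{lem: Y}(c), the map $[Y_\CU/G]\to\widetilde\CU$ is injective on complex points and bijective on their automorphism groups. Both stacks are smooth of the same dimension, so it is an open immersion.

We bound the dimension of the admissible chains that do not come from $Y$. If all $L_s$ are locally free, the condition on $\eta_\xi$ forces each $L_{s-1}\oplus L_s\to T_s$ to be surjective. The chain then comes from $Y_0$, and only a subset of codimension at least two is lost.

In general, let $\tau_s$ be the torsion of $L_s$, and let $t$ be the total length of $\tau_0,\dots,\tau_{r-1}$. Stratify the admissible chains by the local isomorphism types of the $\tau_s$ and $T_s$ at the points of their joint support. For torsion sheaves $\tau,\tau'$, let $\langle\tau,\tau'\rangle_x=\dim\Hom(\tau_x,\tau'_x)$. This is the Euclidean product of the transposed partitions of $\tau_x$ and $\tau'_x$. We have
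\begin{align*}
\dim\operatorname{Aut}L_s&=1+\operatorname{length}\tau_s+\textstyle\sum_x\langle\tau_s,\tau_s\rangle_x,\\
\dim\Hom(L_s,T_j)&=n+\textstyle\sum_x\langle\tau_s,T_j\rangle_x.
\end{align*}
Each point of the support moves with one parameter. So a stratum has dimension
\[
2rn-r-t+\sum_x(1-q_x),\qquad
q_x=\frac12\sum_s\Big(\|T_s-\tau_s\|_x^2+\|T_{s+1}-\tau_s\|_x^2\Big)\in\Z_{\ge0}.
\]
Suppose that $q_x=0$. Then all $\tau_s$ and $T_s$ are isomorphic at $x$. On the fiber over $x$, the maps $\theta_\xi$ then form a map between nonzero bundles of equal rank and different degrees. Such a map is not injective at every point, contrary to admissibility. Hence $q_x\ge1$, and the stratum has codimension at least $t$.

If $t\geq 1$ and the codimension is one, then $t=1$ and all $q_x=1$. Say $\tau_s=\C_x$. Injectivity of $\theta_\xi$ at $z_0=0$ and at $z_\infty=0$ shows that $T_s$ and $T_{s+1}$ are nonzero at $x$. The equation $q_x=1$ then says that both have length one there, and that the other $T_j$ vanish at $x$. At every other point of the support it says that the $T_j$ have total length one. So for each $s$ there is only one such stratum. It is irreducible, and the image of $Z_s\cap Y$ is dense in it by dimension. This completes Step 2. In particular $\widetilde\CU$ is irreducible, if it is nonempty.

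\emph{Step 3: descent to $\CU$.} The map $\phi:\widetilde\CU\to\CU$ is projective, and each fiber is a product of two flag Quot schemes. Let $\mathcal F$ be the stack of coherent sheaves on $\P^1$ with a filtration whose graded pieces have rank one and degrees $k_1,\dots,k_r$, given by one of the sequences \eqref{eq: degrees}. It is an iterated vector bundle stack over a product of stacks of rank one sheaves, so it is irreducible.

We have $k_j-k_i\ge-1$ for $i<j$, so $H^1(\CO(k_j-k_i))=0$. Hence the proper map from $\mathcal F$ to the stack of coherent sheaves is smooth at the split flag. Its target is irreducible, so it is surjective. The balanced bundle is an open point with connected automorphism group, so the fiber over it is irreducible.

For $V\in\CU$ and $D\in\{0,D_0,D_\infty\}$, simplicity gives $\Ext^2(V,V(-D))=0$. Thus $\CU$ is smooth, and a general $V$ is balanced on $D_0$ and on $D_\infty$. It follows that $\phi$ is surjective with irreducible general fiber, and so $\phi_*\CO=\CO$. By Step 2,
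\[
H^0(\CU,\CL)=H^0(\widetilde\CU,\CL)=H^0(Y_\CU,\CL)^G.\qedhere
\]
\end{proof}

\section{Global Sections}\label{sec: sections}

\subsection{Sections on the model}

We first reduce each factor of $Y_0$ to a Hilbert scheme.

\begin{lemma}\label{lem: Quot}
Let $E$ be a rank two bundle on $\P^1$, let $S$ be its surface of one-dimensional quotients, and let $\beta\in K(\P^1)$ have rank $m$. The sections of $\det R\Gamma(T\otimes\beta)$ on $\Quot^n(E)$ are the sections of $(\CO_S(m)\otimes\det\beta)^{\boxtimes n}$ on $S^n$ that transform by $\sgn^{m}$ and vanish to order at least $m$ on the diagonals.
\end{lemma}

\begin{proof}
Both $\Hilb^n(S)$ and $\Quot^n(E)$ map to $\operatorname{Sym}^n\P^1$ with fibers of dimension $n$. So we may restrict both to the large open set of divisors with multiplicities at most two. There the map $E\to\pi_*\CO_Z(1)$ is surjective for each $Z\in\Hilb^n(S)$, where $\pi$ denotes the ruling of $S$. This defines a proper birational morphism from the Hilbert scheme to the Quot scheme. Our bundle pulls back to $\det(\CO_S(1)\otimes\beta)^{[n]}$, which is the symmetrization of $\CO_S(m)\otimes\det\beta$ twisted by $\CO(m)$. Its sections have the stated description by \cite{C1}; see \cite[Theorem 3.6]{CGOT}.
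\end{proof}

\begin{proposition}\label{prop: sections Y}
For $\bw\in\bv^\perp\subset K(X)$ we have $H^0(Y,\lambda(\bw))^G\simeq R(\bw)$, with the parameters \eqref{eq: X data}. These isomorphisms are compatible with multiplication.
\end{proposition}

\begin{proof}
Define classes on $\P^1$ by
\[
\alpha_s=R\pi_*(\bw\otimes A_s)^\vee\otimes K_{\P^1},\qquad
\beta_s=R\pi_*(\bw\otimes B_s)^\vee\otimes K_{\P^1}.
\]
Then $\alpha_s=\beta_s$ for $s\ne c$, and
\[
\rk\beta_s=m_s,\quad \rk\alpha_s=m_s-\kappa_s,\quad \chi(\beta_s(l_s))=nm_s-\chi_s,\quad\deg\beta_s(l_s)=h_s.
\]
From \eqref{eq: complex} and Serre duality on $\P^1$ we get
\begin{equation}\label{eq: lambda}
\lambda(\bw)=\bigotimes_s\det R\Gamma(T_s\otimes\beta_s)\otimes\det R\Gamma(L_s\otimes\alpha_s)^{-1}.
\end{equation}

Let $\lambda_0$ be the bundle on $Y_0$ given by \eqref{eq: lambda} for the unmodified family. Its factors involving $L_s$ are trivial. Trivialize the $L_s$ over $\mathbb A^1$. By Lemma \ref{lem: Quot}, a section of $\lambda_0$ is a polynomial $g$ in the $x_p,u_p,v_p$. For $p$ of color $s$, it involves only the monomials $x_p^{a_p}u_p^{b_p}v_p^{m_s-b_p}$ with
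\[
0\le a_p\le\deg\beta_s+b_pl_{s-1}+(m_s-b_p)l_s=h_s+e_sb_p.
\]
After setting $u_p=y_p$ and $v_p=1$, the conditions of the lemma become (R1) and (R3).

The modification along $Z_s$ removes a quotient of length one from each of $T_s$, $L_s$ and $T_{s+1}$. By \eqref{eq: lambda},
\[
\lambda(\bw)=\lambda_0\Big(-\sum_sk_sZ_s\Big),\qquad k_s=m_s+m_{s+1}-\rk\alpha_s=m_{s+1}+\kappa_s.
\]
So the sections on $Y$ are those $g$ that vanish to order at least $k_s$ along each $W_s$. By \eqref{eq: center}, this means $g\in(x_p-x_q,u_p,v_q)^{k_s}$. Equivalently, $g_b$ vanishes along $x_p=x_q$ to order at least
\[
k_s-b_p-(m_{s+1}-b_q)=\kappa_s+b_q-b_p.
\]
This is (R2).

The $s$-th factor of $G$ scales the $v_p$ of color $s$ and the $u_q$ of color $s+1$. Invariance under it means
\[
nm_s-|b|_s+|b|_{s+1}=\chi(\alpha_s(l_s)).
\]
For $s\ne c$ this is (R4). The remaining equation follows from the others, since the diagonal $\C^\times\subset G$ acts trivially on $Y$, and with weight $\pm\chi(\bv\otimes\bw)=0$ on $\lambda(\bw)$. Finally, \eqref{eq: lambda} and our trivializations are additive in $\bw$. So products of sections correspond to products of polynomials.
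\end{proof}

\subsection{The projective plane}

A torsion-free sheaf $V$ on $\P^2$ is \emph{prioritary} if $\Ext^2(V,V(-1))=0$. This holds if $V$ is semistable, or if it restricts to a balanced bundle on some line. The prioritary sheaves of class $\bv$ form a smooth stack $\CN$. The next lemma is essentially due to Dr\'ezet \cite{D2}, and we include the short argument.

\begin{lemma}\label{lem: unstable}
Under \eqref{eq: DLP}, the semistable locus is large in $\CN$.
\end{lemma}

\begin{proof}
Restriction to a line is smooth on $\CN$, and splitting types with two degrees differing by at least three have codimension at least two. So we may assume that $\mu_{\max}-\mu_{\min}\le2$. We use three facts from \cite{DLP}; see also \cite[Chapters 15 and 16]{LP}.
\begin{itemize}
\item In this range, the Harder--Narasimhan stratum with factors $\bv_1,\dots,\bv_k$ has codimension $-\sum_{i<j}\chi(\bv_i,\bv_j)$, and each $\chi(\bv_i,\bv_j)$ with $i<j$ is nonpositive.
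\item A semistable sheaf is a sum of copies of an exceptional bundle, or has $\disc>1/2$.
\item For $E$ exceptional, \eqref{eq: DLP} gives $\chi(E,\bv)<0$ if $0\le\mu(E)-\mu(\bv)<3$, and $\chi(\bv,E)<0$ if $0\le\mu(\bv)-\mu(E)<3$.
\end{itemize}
Suppose that a stratum with $k\ge2$ has codimension at most one. If $\bv_1$ is a multiple of an exceptional class, then $\chi(\bv_1,\bv)\ge\chi(\bv_1,\bv_1)-1\ge0$, a contradiction. The same applies to $\bv_k$. So for $i=1,k$ the integer $\chi(\bv_i,\bv_i)$ is negative, which means $\disc(\bv_i)\ge\frac12+\frac1{2r_i^2}$ with $r_i=\rk\bv_i$. Put $t=\mu(\bv_1)-\mu(\bv_k)\in[0,2]$. By Riemann--Roch,
\[
-\chi(\bv_1,\bv_k)=r_1r_k\Big(\disc(\bv_1)+\disc(\bv_k)-\frac{(t-1)(t-2)}2\Big)\ge\frac{r_1}{2r_k}+\frac{r_k}{2r_1}\ge1.
\]
Equality throughout forces $\bv_1=\bv_k$, which is impossible in a Harder--Narasimhan filtration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sections}]
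Let $\sigma:X=\F_1\to\P^2$ be the blowup of a point $o$, with exceptional curve $D_0$. The class $\sigma^*\bv$ has the form \eqref{eq: v on X} with all $\epsilon_s=0$, and $n\geq1$ because $\disc(\bv)>0$. For $\sigma^*\bw$, the parameters \eqref{eq: X data} reduce to \eqref{eq: plane data}.

Let $V$ be the sheaf at a point of $Y$. By Lemmas \ref{lem: admissible} and \ref{lem: Y}(a), each graded piece of $V|_{D_0}$ is $\CO$ or $\CO(-1)\oplus\C_x$. The theorem on formal functions gives $R^1\sigma_*V=0$. Hence the sheaves $\sigma_*V$ form a flat family of torsion-free sheaves of class $\bv$.

These sheaves are prioritary. Indeed, if all $v_s$ are surjective, then $V|_{D_0}$ is trivial and $V=\sigma^*\sigma_*V$, so $\sigma_*V$ is balanced on a general line through $o$. Otherwise all $u_s$ are surjective. Then $V|_{D_\infty}$ is an iterated extension of copies of $\CO$ and $\CO(-1)$, so it is balanced. We obtain a morphism $[Y/G]\to\CN$. By the projection formula it pulls $\lambda(\bw)$ back to $\lambda(\sigma^*\bw)$.

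Let $\CU$ be the stack of stable sheaves of class $\bv$ that are locally free at $o$. The functor $\sigma^*$ identifies it with an open substack of the simple sheaves on $X$. Its image in $M(\bv)$ is large, because a sheaf has finitely many singular points and $\mathrm{PGL}_3$ acts transitively on $\P^2$. Lemma \ref{lem: unstable} and Proposition \ref{prop: comparison} now give maps
\begin{multline*}
H^0(M(\bv),\lambda(\bw))\to H^0(\CN,\lambda(\bw))\to H^0(Y,\lambda(\sigma^*\bw))^G\\
\hookrightarrow H^0(\CU,\lambda(\bw))=H^0(M(\bv),\lambda(\bw)).
\end{multline*}
Their composition is the identity, so the inclusion is an isomorphism. Proposition \ref{prop: sections Y} finishes the proof.
\end{proof}

\subsection{Hirzebruch surfaces}

\begin{proof}[Proof of Theorem \ref{thm: Hirzebruch}]
It is enough to identify the sections with $R(\bw)$, because the analysis of $R(\bw)$ in Section \ref{sec: trailing} allows arbitrary parameters. In this proof, bounds are independent of $n$.

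A sheaf $V$ parametrized by $Y$ is a sum of copies of $\CO$ and $\CO(-1)$ on a general fiber, so $\Ext^2(V,V)=0$. Lemmas \ref{lem: admissible} and \ref{lem: Y}(a) give $h^0(V(-f)|_{D_\infty})\le1$. So on a general curve in $|D_\infty|$, the summands of $V$ have degree at most one. The polarization is a positive combination of $f$ and $D_\infty$, and hence $\mu_{\max}(V)$ is at most some constant $\mu_0$. Thus $[Y/G]$ maps to the smooth stack $\CN'$ of torsion-free sheaves of class $\bv$ with $\Ext^2(V,V)=0$ and $\mu_{\max}\le\mu_0$. As in the previous proof, it suffices to show that the stable locus is large in $\CN'$ for $n\gg0$.

If $V\in\CN'$ is not slope stable, it has a saturated subsheaf $V'$ of smaller rank and of slope $\mu_{\max}(V)$. Put $V''=V/V'$. The Harder--Narasimhan slopes of $V'$ and $V''$ are bounded. So their discriminants are bounded below by the Bogomolov inequality, and the groups $\Ext^2$ between them have bounded dimension by the Le Potier--Simpson estimate \cite[\S\S3.3, 3.4]{HL}. By the deformation theory of filtered sheaves \cite[\S2.A]{HL}, such $V$ have codimension at least $-\chi(V',V'')$ minus a constant.

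Let $r',r''$ be the ranks, and let $\zeta=c_1(V'')/r''-c_1(V')/r'$. Then
\begin{align*}
r\disc V&=r'\disc V'+r''\disc V''-\tfrac{r'r''}{2r}\zeta^2,\\
-\chi(V',V'')&=r'r''\big(\disc V'+\disc V''-\tfrac12\zeta^2+\tfrac12\zeta\cdot K_X-1\big).
\end{align*}
The degree of $\zeta$ is bounded. By the Hodge index theorem, $-\zeta^2$ is bounded below and $|\zeta\cdot K_X|\le-\frac12\zeta^2+O(1)$. Since $\disc V\to\infty$ with $n$, so does $-\chi(V',V'')$.
\end{proof}

\section{Trailing Terms and Polytopes}\label{sec: trailing}

In Sections \ref{sec: necessity} and \ref{sec: construction}, the parameters $m_s,h_s,e_s,\kappa_s$ are arbitrary integers. We may assume that all $m_s\ge0$, since otherwise $R(\bw)=0$ and (1) has no solutions. Let $R_\Bbbk$ be the space of polynomials over a field $\Bbbk$ that satisfy (R1)--(R3). It is graded by the numbers $|b|_s$, and (R4) only selects some of the graded pieces. So Theorem \ref{thm: trailing} follows once we show that $\nu(R_\C\setminus0)$ is the set $\CP$ of integer solutions of (1), (3) and (4).

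The \emph{trailing part} of $g\ne0$ is $g_b(x)y^b$, where $b$ is lexicographically smallest with $g_b\ne0$. For $b$ satisfying (1), put
\[
\Pi_b=\prod_{p<q}(x_p-x_q)^{N_{pq}(b)}.
\]
A polynomial $\varphi(x)$ is \emph{$b$-symmetric} if it is symmetric in the variables of each block of $b$.

Write $J_p=a_p-\sum_{q<p}N_{pq}(b)$. Conditions (3) and (4) say that
\begin{equation}\label{eq: riggings}
0\le J_p\le P_p(b)\ \text{ for all $p$, and $J$ is weakly increasing on each block.}
\end{equation}
These $J$ are exactly the trailing exponents of the $b$-symmetric polynomials $\varphi$ with $\deg_{x_p}\varphi\le P_p(b)$ for all $p$. The trailing exponent of $\Pi_b$ is $(\sum_{q<p}N_{pq}(b))_p$. Hence $\CP$ is the set of values $\nu(\Pi_b\varphi y^b)$ for such $b$ and $\varphi$.

\subsection{Necessary conditions}\label{sec: necessity}

\begin{lemma}\label{lem: necessary}
If $0\neq g\in R_\C$, then $\nu(g)\in\CP$.
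\end{lemma}

\begin{proof}
Let $g_by^b$ be the trailing part. By symmetry and (R3), $b$ satisfies (1).

Let $p<q$ have color $s$. Let $g'$ be the sum of the $g_{b'}y^{b'}$ for which $b'_p+b'_q=b_p+b_q$ and $b'$ agrees with $b$ at all other indices. The ideal $\mathfrak a=(x_p-x_q,y_p-y_q)$ is homogeneous for the corresponding grading, so $g'\in\mathfrak a^{m_s}$. Minimality of $b$ gives $b'_p\ge b_p$ in each term, and symmetry then gives $b'_q\ge b_p$. After dividing $g'$ by a monomial in $y$, we obtain a form of degree $b_q-b_p$ in $y_p,y_q$ with coefficients in $\C[x]$. It still lies in the primary ideal $\mathfrak a^{m_s}$. Expanding it in $y_p-y_q$ and $y_q$ shows that its coefficients are divisible by $(x_p-x_q)^{m_s-(b_q-b_p)}$.

Together with (R2), this gives $g_b=\Pi_b\varphi$ for a polynomial $\varphi$. An adjacent transposition within a block of color $s$ multiplies both $g_b$ and $\Pi_b$ by $(-1)^{m_s}$, so $\varphi$ is $b$-symmetric. Finally, (R3) gives $\deg_{x_p}\varphi\le P_p(b)$.
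\end{proof}

\subsection{Construction of sections}\label{sec: construction}

Let $\widetilde R_\Bbbk\subset\Bbbk[x^{\pm1},y]$ be the space defined by (R1), (R2) and the bounds $b_p\le m_s$. Let $R^0_\Bbbk$ be the subspace where all terms have $a_p\ge0$ for all $p$. Let $R^\infty_\Bbbk$ be the subspace where all terms have $a_p\le h_s+e_sb_p$ for all $p$. Then $R_\Bbbk=R^0_\Bbbk\cap R^\infty_\Bbbk$.

\begin{lemma}\label{lem: one chart}
Let $b$ satisfy (1), and let $\varphi\ne0$ be a $b$-symmetric polynomial over $\Bbbk$. Then $\Pi_b\varphi y^b$ is the trailing part of an element of $R^0_\Bbbk$. If $\deg_{x_p}\varphi\le P_p(b)$ for all $p$, it is also the trailing part of an element of $R^\infty_\Bbbk$.
\end{lemma}

\begin{proof}
Suppose first that $r=2$ and $\kappa_0+\kappa_1>0$. Lowering both $\kappa_s$ by one lowers every $N_{pq}$ between different colors by one. A solution in $R^0_\Bbbk$ for the lowered parameters can be multiplied by $\prod_{i,j}(x_{0,i}-x_{1,j})$. So for $r=2$ we may assume that $\kappa_0+\kappa_1\le0$. Then at most one of the two values defining $N_{pq}$ is positive, and $N_{pq}$ is their sum.

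For $k\in\Z$ let $K^\circ_{s,k}=\{i:b_{s,i}\ge k\}$. The blocks of $b$ are the nonempty differences $K^\circ_{s,k}\setminus K^\circ_{s,k+1}$. By division of monic polynomials, the elementary symmetric functions of a block are polynomials in those of the sets $K^\circ_{s,k}$. So $\varphi=F(K^\circ)$, where $F$ is a polynomial in the elementary symmetric functions of the variables $x_{s,i}$, $i\in K^\circ_{s,k}$.

Let $K=(K_{s,k})$ run over all families of subsets of $\{1,\dots,n\}$ with $|K_{s,k}|=|K^\circ_{s,k}|$. They need not be nested, and there is a choice only for $1\le k\le m_s$. For a subset $U$, let $\sgn(U)$ be the sign of the shuffle that lists $U$ before its complement, and put
\[
\Omega_s(U)=\sgn(U)\prod_{i\in U}y_{s,i}\prod_{\substack{i<j\\ i,j\in U}}(x_{s,i}-x_{s,j})\prod_{\substack{i<j\\ i,j\notin U}}(x_{s,i}-x_{s,j}).
\]
Define
\begin{equation}\label{eq: sum}
g=\sum_KF(K)\prod_s\Bigg(\prod_{k=1}^{m_s}\Omega_s(K_{s,k})\ \prod_{k\in\Z}\ \prod_{\substack{i\notin K_{s,k+\kappa_s}\\ j\in K_{s+1,k}}}(x_{s,i}-x_{s+1,j})\Bigg).
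\end{equation}
The products are finite, and clearly $\deg_{y_p}g\le m_s$ for $p$ of color $s$.

We check (R1). Let $\psi(U)$ be a fixed polynomial in the elementary symmetric functions of the $x_{s,i}$ in $U$ and of those outside $U$. Then $\sum_U\Omega_s(U)\psi(U)$, summed over subsets of a given size, is alternating in color $s$. Apart from the $\Omega_s$, the summand of \eqref{eq: sum} is a fixed polynomial in such elementary symmetric functions. Expand it into monomials. This writes $g$ as a combination, with coefficients symmetric in each color, of products having $m_s$ alternating factors of each color $s$. Each such product satisfies (R1).

Next let $p=(s,i)$ and $q=(s+1,j)$. A summand with $y$-exponent $b'$ contains $x_p-x_q$ once for each $k$ with $j\in K_{s+1,k}$ and $i\notin K_{s,k+\kappa_s}$. The number of such $k$ is at least
\[
\sum_{k\in\Z}\big(\mathbf 1_{j\in K_{s+1,k}}-\mathbf 1_{i\in K_{s,k+\kappa_s}}\big)=\kappa_s+b'_q-b'_p.
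\]
This proves (R2), so $g\in R^0_\Bbbk$.

Each $K^\circ_{s,k}$ is a final segment. Hence $K=K^\circ$ is the unique summand with the smallest $y$-exponent, and that exponent is $b$. In this summand the number of $k$ just considered is exactly $(\kappa_s+b_q-b_p)_+$. Two indices $p,q$ of color $s$ lie on the same side of $K^\circ_{s,k}$ for exactly $m_s-|b_p-b_q|$ values of $k$ in $[1,m_s]$. So the trailing part of $g$ is $\pm\Pi_b\varphi y^b$.

For the second claim, let $\iota$ be the involution that replaces each exponent $a_p$ by $h_s+e_sb_p-a_p$. It is the substitution $(x_p,y_p)\mapsto(x_p^{-1},x_p^{e_s}y_p)$, followed by multiplication by a monomial symmetric in each color. So it preserves $\widetilde R_\Bbbk$ and exchanges $R^0_\Bbbk$ with $R^\infty_\Bbbk$. It sends $\Pi_b\varphi y^b$ to $\pm\Pi_b\varphi^*y^b$, where $\varphi^*=\varphi(x^{-1})\prod_px_p^{P_p(b)}$ is again a $b$-symmetric polynomial. Apply the first claim to $\varphi^*$.
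\end{proof}

The two elements given by Lemma \ref{lem: one chart} are usually different. In positive characteristic they can be merged.

\begin{lemma}\label{lem: merge}
Let $\Bbbk$ be the prime field of odd characteristic $\ell$. If $g_0\in R^0_\Bbbk$ and $g_\infty\in R^\infty_\Bbbk$ have the same trailing part, then some element of $R_\Bbbk$ has this trailing part.
\end{lemma}

\begin{proof}
Let the \emph{excess} of an element of $R^0_\Bbbk$ be the maximum of $a_p-h_s-e_sb_p$ over all its terms and all $p$. If the excess $t$ of $g_0$ is at most zero, then $g_0\in R_\Bbbk$. So let $t>0$. By induction, it suffices to find $g\in R^0_\Bbbk$ with the same trailing part and smaller excess.

Choose a power $Q$ of $\ell$ such that all exponents in $g_\infty$ exceed $-Q$. Let $\Phi$ be the linear map that sends $x^{Qa}y^{Qb}$ to $x^ay^b$ and kills all other monomials. It commutes with permutations of the variables, and $\Phi(\psi^Q\psi')=\psi\,\Phi(\psi')$. Put
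\[
\widehat g=g_0^{Q-1}g_\infty,\qquad g=\Phi(\widehat g).
\]
The trailing part of $\widehat g$ is the $Q$-th power of that of $g_0$. So $g$ and $g_0$ have the same trailing part.

The exponents in $\widehat g$ exceed $-Q$, so those in $g$ are nonnegative. For $p$ of color $s$, each term of $\widehat g$ has $b_p\le Qm_s$ and $a_p-Qh_s-e_sb_p\le(Q-1)t$. So each term of $g$ has $b_p\le m_s$, and the excess of $g$ is at most $(Q-1)t/Q<t$.

Let $p$ and $q$ have colors $s$ and $s+1$. By (R2) for the $Q$ factors, the coefficient of $y^{Qb}$ in $\widehat g$ vanishes along $x_p=x_q$ to order at least $Q(\kappa_s+b_q-b_p)$. Applying $\Phi$ gives (R2) for $g$.

Finally, let $p\ne q$ have color $s$, and write $m=m_s$ and $\mathfrak a=(x_p-x_q,y_p-y_q)$. Since $Q$ is odd, the transposition of $p$ and $q$ multiplies $\widehat g$, and hence $g$, by $(-1)^m$. This proves (R1) if $m=0$, so let $m\geq1$. We have $\widehat g\in\mathfrak a^{Qm}$. If $i+j=Qm$, then $\lfloor i/Q\rfloor+\lfloor j/Q\rfloor\ge m-1$, and therefore $g\in\mathfrak a^{m-1}$. The transposition acts on $\mathfrak a^{m-1}/\mathfrak a^m$ by $(-1)^{m-1}$. So the class of $g$ in this quotient is zero, and (R1) holds.
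\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: trailing}]
Over a prime field $\Bbbk$ of odd characteristic, Lemmas \ref{lem: one chart} and \ref{lem: merge} show that every point of $\CP$ is a trailing exponent in $R_\Bbbk$. Hence $\dim R_\Bbbk\ge|\CP|$.

Condition (R3) allows finitely many monomials. Conditions (R1) and (R2) express symmetry and the vanishing of certain coefficients after a substitution $x_p=x_q+x'$, $y_p=y_q+y'$. So they form a finite linear system with integer coefficients that does not depend on $\Bbbk$. Its rank over $\C$ equals its rank modulo a large prime, which gives $\dim R_\C\ge|\CP|$.

A finite-dimensional space of polynomials has as many trailing exponents as its dimension. By Lemma \ref{lem: necessary}, it follows that $\nu(R_\C\setminus0)=\CP$.
\end{proof}

\subsection{Dimension formulas}

\begin{proof}[Proof of Corollary \ref{cor: count}]
We count the trailing exponents in the form \eqref{eq: riggings}. For a block $B$ with $P_B\ge0$, there are $\binom{P_B+|B|}{|B|}$ weakly increasing sequences of length $|B|$ in $[0,P_B]$.
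\end{proof}

\begin{example}
Let $r=2$, $c=0$ and $\rho=0$, so that $\lambda(\bw)$ is the $d$-th power of the Donaldson bundle. Here $m_0=m_1=d$, $\chi_0=-d$ and $\chi_1=0$. Let $n_k$ and $n'_k$ be the numbers of entries of $b$ equal to $k$ in colors $0$ and $1$. Put
\[
\psi_k=\sum_j(n'_j-n_j)(j-k)_+.
\]
Then $\psi_k=0$ unless $0<k<d$, and $n'_k-n_k=\psi_{k-1}-2\psi_k+\psi_{k+1}$. An entry equal to $k$ has vacancy number $d-k-2\psi_k$ in color $0$, and $2\psi_k$ in color $1$. If one of these two functions had a negative minimum on $[0,d]$, the first $k$ attaining it would occur as an entry of that color. So $0\le2\psi_k\le d-k$ for $0\le k\le d$.

For $d\le2$ only $\psi=0$ occurs, and for $d=3$ there is also $\psi_1=1$. Summing the counts over $n$ with weight $t^n$ gives
\[
\frac1{(1-t)^3},\qquad\frac1{(1-t)^6},\qquad\frac{1+t^2}{(1-t)^{10}}
\]
for $d=1,2,3$. For $d=4$ and $n=3$, the choices $(\psi_1,\psi_2)=(0,0),(1,0),(0,1),(1,1)$ contribute
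\[
680+45+15+31=771.
\]
This is the coefficient of $t^3$ in $(1+6t^2+t^3)/(1-t)^{15}$. All of these values agree with those found by wall-crossing in \cite{G}.
\end{example}

\begin{example}
Let $r=2$, $c=0$ and $n=4$, and let $\bw$ be the class of $\mathcal I_o(1)$ for a point $o$. Then $\rho=d=1$, $(m_0,m_1)=(1,2)$ and $(\chi_0,\chi_1)=(0,2)$. Three vectors $b$ occur:
\[
(0000;\,0011),\qquad(0011;\,0112),\qquad(0001;\,0012).
\]
They contribute $1+3+2=6$. This equals $h^0(\P^2,\CO(2))$, as strange duality predicts.
\end{example}

\subsection{The Newton--Okounkov polytopes}

By Theorem \ref{thm: sections}, $\nu$ is a valuation on the Cox ring of $M(\bv)$, with one-dimensional leaves in each degree. The Newton--Okounkov body of $\lambda(\bw)$ is the closed convex hull of
\[
\bigcup_{k\ge1}\frac1k\,\nu\big(R(k\bw)\setminus0\big).
\]

\begin{proof}[Proof of Theorem \ref{thm: NO}]
On the region (1), the function $N_{pq}$ is affine if $p$ and $q$ have the same color. Otherwise it is a maximum of affine functions. So (1)--(3) define a rational polytope. Its projection to the $b$-coordinates is the polytope $\Sigma$ given by (1), (2) and the inequalities $P_p(b)\ge0$.

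Let $\Delta$ be cut out by (1)--(3), together with the inequality $a_{s,i+1}\ge a_{s,i}+m_s$ for each $(s,i)$ such that $b_{s,i}=b_{s,i+1}$ on all of $\Sigma$. This is a rational polytope, and it contains every real solution of (1)--(4). Taking $J=0$ in \eqref{eq: riggings} shows that $\Delta$ projects onto $\Sigma$. A relative interior point of $\Delta$ therefore lies over a relative interior point of $\Sigma$. At such a point, an equality $b_{s,i}=b_{s,i+1}$ holds only if it holds on all of $\Sigma$. Hence the relative interior of $\Delta$ consists of solutions of (1)--(4), and $\Delta=\Delta(\bw)$.

The parameters $m_s,\chi_s,h_s,\kappa_s$ are linear in $\bw$, while $e_s$ does not depend on $\bw$. By Theorem \ref{thm: trailing}, the set $\nu(R(k\bw)\setminus0)$ lies in $k\Delta$ and contains all lattice points of its relative interior. So the Newton--Okounkov body is $\Delta$. If $\Delta$ is nonempty, it also follows that
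\[
h^0(M(\bv),\lambda(k\bw))=\vol(\Delta)\,k^{\dim\Delta}+O(k^{\dim\Delta-1})
\]
for sufficiently divisible $k$. This proves the statements on dimension and volume.
\end{proof}

\end{document}
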